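\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=22mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\claim}[1]{\smallskip\noindent\textsc{#1.}}

\begin{document}
\title{Carleson measure estimates and uniform rectifiability in Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Om$ be a corkscrew open set with Ahlfors regular boundary of codimension one in a Carnot group. We prove that the Carleson measure estimate, the $\ep$-approximability and the quantitative Fatou property of bounded subelliptic harmonic functions are each equivalent to the strong geometric lemma for $\partial\Om$. Solvability of the $L^p$ Dirichlet problem implies all four. No connectivity is assumed. This extends theorems of Hofmann--Martell--Mayboroda, Garnett--Mourgoglou--Tolsa and Bortz--Hofmann to Carnot groups of any step, including the first Heisenberg group.
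\end{abstract}
\maketitle

\section{Introduction}

In Euclidean space, Carleson measures generated by bounded harmonic functions detect the geometry of the boundary. Hofmann, Martell and Mayboroda~\cite{hmm} showed that uniform rectifiability implies Carleson measure estimates and $\ep$-approximability. Garnett, Mourgoglou and Tolsa~\cite{gmt} proved the converse, and Bortz and Hofmann~\cite{bh} added the quantitative Fatou property to the equivalence. Uniform rectifiability is also necessary for solving the Dirichlet problem with $L^p$ data~\cite{hlmn,mt}. Parabolic counterparts appeared recently in~\cite{bhmn,bhhw}.

Much less is known for sub-Laplacians. Harmonic measure was studied on NTA domains in~\cite{cg} and on smooth domains with outer balls in~\cite{cgn}, and $L^2$ boundary value problems were solved on flag domains in~\cite{ov}. Motivated by uniform rectifiability and $\ep$-approximability, Adamowicz and Grysz\'owka~\cite{ag} proved Carleson estimates on NTA domains in the Heisenberg groups $\mathbb H^n$, with the Green function as the weight; see also~\cite{gr}. We determine exactly when the estimate holds with the distance to the boundary as the weight.

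Throughout, $\G$ is a Carnot group of homogeneous dimension $Q\ge3$, $q=Q-1$, and $\nabla$ is the horizontal gradient. We write $E=\partial\Om$, $\sigma=\mathcal H^q|_E$ and $d_E=d(\cdot,E)$. The number $\beta(x,r)$ measures the $L^2$ distance from $E$ to vertical hyperplanes, and $\mathcal N_{\alpha,\ep,r}h$ counts the $\ep$-oscillations of $h$ in a truncated cone. See Section 2 for the definitions.

\begin{theorem}\label{main}
Let $\Om\subset\G$ be an open set with $q$-regular boundary which satisfies the interior corkscrew condition. The following are equivalent, where $B=B(\xi,r)$ ranges over the balls with $\xi\in E$ and $r<\diam E$, and $h$ over the harmonic functions in $\Om$ with $|h|\le1$.
\begin{itemize}
\item[(a)] (Strong geometric lemma.) $\int_B\int_0^r\beta(x,t)^2\frac{\mathrm dt}{t}\ud\sigma(x)\le Cr^q$.
\item[(b)] (Carleson measure estimate.) $\int_{B\cap\Om}|\nabla h|^2d_E\ud x\le Cr^q$.
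\item[(c)] ($\ep$-approximability.) For every $h$ and $\ep>0$ there is $\varphi\in HW^{1,1}_{loc}(\Om)$ with $|h-\varphi|\le\ep$ and $\int_{B\cap\Om}|\nabla\varphi|\ud x\le C_\ep r^q$ for all $B$.
\item[(d)] (Quantitative Fatou property.) $\int_B\mathcal N_{\alpha,\ep,r}h\ud\sigma\le C_{\alpha,\ep}r^q$ for all $\alpha,\ep>0$.
\end{itemize}
All implications are quantitative.
\end{theorem}

In $\mathbb R^n$, condition (a) is one of the equivalent definitions of uniform rectifiability~\cite{ds}, and it is the one meant in our title.

\begin{cor}\label{cor}
Let $\Om$ be as in Theorem~\ref{main}.
\begin{itemize}
\item[(1)] If the $L^p$ Dirichlet problem is solvable in $\Om$ for some $1<p<\infty$, then (a)--(d) hold.
\item[(2)] If one of (a)--(d) holds, then $\sigma$-almost all of $E$ is covered by countably many intrinsic Lipschitz graphs.
\end{itemize}
\end{cor}

Intrinsic Lipschitz graphs in $\mathbb H^n$, $n\ge2$, satisfy (a) by~\cite{cly1}, so (b)--(d) hold in the domains they bound. In $\mathbb H^1$ the constant in (a) is not controlled by the Lipschitz constant~\cite[Theorem 1.2]{cly2}, and hence neither are the constants in (b)--(d).

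Sections 3 and 4 show that (a) implies the other conditions. The main difficulty is the converse. The argument of~\cite{gmt} uses the antisymmetry of the Riesz kernel and the theorem of Nazarov, Tolsa and Volberg~\cite{ntv}. That of~\cite{hlmn} uses the subharmonicity of $|\nabla u|^2$ for harmonic $u$. Both the antisymmetry and the subharmonicity fail already in $\mathbb H^1$. We replace them by an alternative: on a fixed portion of the boundary, either the Green function becomes steeper by a fixed factor, or the $\beta$-numbers are square summable.

Call $u$ \emph{admissible} if it is continuous, nonnegative, and harmonic in $\{u>0\}$. Call $B(z,r)$ an \emph{$m$-ball} for $u$, where $m>0$, if $u$ is admissible in $B(z,r)$, $u(z)=0$, and
\[
u(x)\ge m\big(L(x)-\|z^{-1}x\|^2/r\big),\qquad x\in B(z,r),
\]
for some affine $L$ with $L(z)=0$ and $|\nabla L|=1$. This property persists when $m$ or $r$ is decreased, and it implies $z\in\partial\{u>0\}$.

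\begin{theorem}\label{key}
Let $E$ be $q$-regular. There is $c>0$, depending only on $\G$ and the regularity constant, with the following property. Let $B(z,r)$ be an $m$-ball for $u$, let $B(z,r)\cap\partial\{u>0\}\subset E$, and let $\tau>0$. Then there are finitely many disjoint balls $B(z_i,r_i)\subset B(z,r)$ with $z_i\in E$ and
\[
\sum_ir_i^q\ge cr^q,\qquad\int_{r_i}^r\beta(z_i,t)^2\frac{\mathrm dt}t\le\frac1c,
\]
each of which is a $(1+c)m$-ball for $u$ or has radius at most $\tau$.
\end{theorem}

We prove this in Section 5 and deduce the converse in Section 6, using the stopping time and random signs of~\cite{gmt}. One-sided flatness goes back to Alt and Caffarelli~\cite{ac}, and we linearize to a Neumann problem in the viscosity sense as De Silva does in~\cite{de}. Here, however, no free boundary condition is given. The absence of steeper balls gives the linearized Neumann data a sign, and conservation of flux then forces these data to be small.

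\section{Preliminaries}

Unless indicated otherwise, constants depend only on $\G$, on the regularity and corkscrew constants, and on the constants in the hypothesis being assumed.

\subsection{Carnot groups}
We refer to~\cite{blu,fs} for background. The Lie algebra $V_1\oplus\dots\oplus V_s$ consists of left-invariant vector fields, and $T\in V_k$ has degree $k$. A fixed inner product on $V_1$ determines $\nabla$, the sub-Laplacian $\Delta$ and the Carnot--Carath\'eodory distance $d$. We write $|x|=d(0,x)$, $\delta_r$ for the dilations, and $\|\cdot\|$ for a homogeneous norm whose $2s!$-th power is a polynomial. A function $L$ is \emph{affine} if it is an affine function of the first layer coordinates. If $|\nabla L|=1$, then $|L|$ is the distance to the vertical hyperplane $\{L=0\}$. A smooth function differs from its affine Taylor polynomial at $x$ by $O(d(x,\cdot)^2)$.

Given a unit vector $Y\in V_1$, let $y$ be the affine function with $y(0)=0$ and $\nabla y=Y$. Put
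\[
W=\{y=0\},\qquad\G_+=\{y>0\},\qquad x^t=x\exp(tY).
\]
A \emph{line} is a curve $t\mapsto x^t$. In the coordinates $(w,t)=w^t$, $w\in W$, we have $\mathrm dx=\mathrm dw\ud t$ and $Y=\partial_t$. The lines meeting $B(x,r)$ have $\mathrm dw$-measure comparable to $r^q$. Complete $Y$ to an orthonormal basis by fields $X_j$, and put $\nabla'=(X_j)_j$. On the slice $\{y=t\}$ the $X_j$ are left-invariant fields of $W$ depending polynomially on $t$. The formula for conjugation gives
\begin{equation}\label{conj}
d(x^t,z^t)\lesssim d(x,z)+d(x,z)^{1/s}|t|^{1-1/s}.
\end{equation}

For a $1$-Lipschitz function $D\ge0$ there is a smooth \emph{Whitney partition of unity} $\{\phi_j\}$ on $\{D>0\}$. It is subordinate to balls $B(x_j,D(x_j)/10)$ of bounded overlap, and derivatives of degree $k$ of $\phi_j$ are $O(D^{-k})$. Fix a small $c_0\le1/100$. If $D>0$, the function $\rho=2c_0\sum D(x_j)\phi_j$, called the \emph{regularization of $c_0D$}, satisfies
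\begin{equation}\label{reg}
c_0D\le\rho\le3c_0D,\qquad|\nabla\rho|\le1/100,\qquad|T\rho|\lesssim\rho^{1-\deg T}.
\end{equation}
We also fix a smooth nondecreasing $\chi$ with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$.

\subsection{Geometry of domains}
A closed set $E$ is \emph{$q$-regular} if $\sigma(B(\xi,r))\approx r^q$ for $\xi\in E$ and $r<\diam E$. The \emph{interior corkscrew condition} requires each such $B(\xi,r)\cap\Om$ to contain a ball of radius $cr$. An \emph{intrinsic Lipschitz graph} is a set on which $|y(x)-y(z)|\le\lambda d(x,z)$, for some $Y$ and some $\lambda<1$. For any $x\in\G$ set
\[
\beta(x,r)^2=\inf\Big\{r^{-q-2}\int_{B(x,r)}L^2\ud\sigma:\ L\text{ affine},\ |\nabla L|=1\Big\}.
\]
Then $\beta\lesssim1$, and $\beta(x,r)\lesssim\beta(x',r')$ if $B(x,r)\subset B(x',r')$ and $r\approx r'$.

\begin{lem}\label{planes}
Let $B=B(\xi,r)$, $\xi\in E$, $r\lesssim\diam E$. If $L,L'$ are affine with unit gradients and $\nabla L\cdot\nabla L'\ge0$, then
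$\sup_B|L-L'|+r|\nabla L-\nabla L'|\lesssim r^{-q}\int_B(|L|+|L'|)\ud\sigma$.
\end{lem}
\begin{proof}
Let $r=1$, call the right-hand side $b$, and put $\theta=|\nabla L-\nabla L'|$. On half of $E\cap B$ we have $|L\pm L'|\lesssim b$. The gradients of $L\pm L'$ are orthogonal. So if $t=b/\theta<1$, this set is covered by $Ct^{2-Q}$ balls of radius $t$, and has measure $O(t)$. Hence $\theta\lesssim b$, and the lemma follows.
\end{proof}

We use Christ's dyadic cubes on $E$, see~\cite{ch}. A cube $I$ has a size $\ell(I)\in2^{\mathbb Z}$ and a centre $z_I$ with $E\cap B(z_I,c\ell(I))\subset I\subset B(z_I,\ell(I))$. Cubes have \emph{small boundaries}: the points within $t\ell(I)$ of both $I$ and $E\setminus I$ have measure $O(t^c\sigma(I))$ for $t<1$. If $E$ is bounded, the largest cube is $E$, with $2\diam E\le\ell(E)\lesssim\diam E$.

Numbers $a_I\ge0$ are \emph{Carleson} if $\sum_{I\subset J}a_I\sigma(I)\lesssim\sigma(J)$ for all $J$. A family of cubes is Carleson if its indicator is. For each fixed $K\ge1$, condition (a) says that $\beta(z_I,K\ell(I))^2$ is Carleson. We recall the John--Nirenberg lemma~\cite[Lemma IV.1.12]{ds}: the $a_I$ are Carleson provided that, for some $N,c>0$,
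\begin{equation}\label{JN}
\sigma\Big\{x\in J:\sum_{I:\,x\in I\subset J}a_I\le N\Big\}\ge c\sigma(J)\quad\text{for all }J.
\end{equation}

\subsection{Harmonic functions and Green functions}
Harmonic means $\Delta h=0$. We use interior estimates, the Harnack inequality and the maximum principle freely. The fundamental solution satisfies $\mathcal E(x,z)\approx d(x,z)^{2-Q}$. Let $\om^p$ be the harmonic measure of $\Om$ and $G(x,p)=\mathcal E(x,p)-\int\mathcal E(x,\cdot)\ud\om^p$ its Green function. For $\xi\in E$ and $r,\,Cd_E(x)<\diam E$ we have the standard estimates
\begin{gather}
1-\om^x(B(\xi,r))\lesssim(d(x,\xi)/r)^c,\qquad\om^x(B(\xi,r))\lesssim(r/d(x,\xi))^{Q-2},\label{hm}\\
G(x,p)\lesssim d_E(x)^{2-Q}\om^p\big(B(x,Cd_E(x))\big)\quad\text{if }d(x,p)\ge d_E(x)/2.\label{green}
\end{gather}
Indeed, the potential $r^{-1}\int_{B(\xi,r)}\mathcal E(x,\cdot)\ud\sigma$ is bounded, is $\gtrsim1$ on $B(\xi,r)$, and is $O(K^{2-Q})$ off $B(\xi,Kr)$. Comparison with it and iteration give the first estimate, and the regularity of all boundary points. The second follows by comparison with $\mathcal E(\cdot,\xi)$, and the third by the maximum principle in $p$. The function $G(\cdot,p)$ vanishes off $\Om$. Away from $p$ it is admissible, with $\Delta G(\cdot,p)=\om^p$ and $\partial\{G(\cdot,p)>0\}\subset E$.

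\subsection{Nontangential notions}
Let $\Gamma_\alpha(\xi)=\{x\in\Om:d(x,\xi)<(1+\alpha)d_E(x)\}$ and $N_\alpha h(\xi)=\sup_{\Gamma_\alpha(\xi)}|h|$. The \emph{$L^p$ Dirichlet problem is solvable} if, for some $\alpha>0$, we have $\|N_\alpha h\|_{L^p(\sigma)}\lesssim\|g\|_{L^p(\sigma)}$ whenever $g\in C_c(E)$ and $h(x)=\int g\ud\om^x$. The \emph{counting function} $\mathcal N_{\alpha,\ep,r}h(\xi)$ is the supremum of those $k$ for which there are paths $P_1,\dots,P_k$ in $\Gamma_\alpha(\xi)\cap B(\xi,r)$ with
\[
\operatorname{osc}_{P_i}h>\ep,\qquad\max_{P_{i+1}}d(\cdot,\xi)\le\tfrac12\min_{P_i}d(\cdot,\xi).
\]
We use paths because the cones may be disconnected.

\section{Two integration by parts formulas}

The next lemma adapts the integration by parts of Kenig and Pipher~\cite{kp} to a setting in which the boundary is not flattened. The resulting commutators are handled by induction on the degree.

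Let $f>0$ be smooth in an open set $U$, with $\frac12\le Yf\le|\nabla f|\le2$. With $T$ running over a graded basis of the Lie algebra, put
\[
[g]=\sum_Tf^{\deg T}|Tg|,\qquad\gamma=[\nabla f]+\sum_{\deg T\ge2}f^{\deg T-1}|Tf|,\qquad\nu=\frac{\nabla'f}{Yf}.
\]

\begin{lem}\label{ibp}
For $0\le\psi\in C_c^\infty(U)$ and $g\in C^\infty(U)$,
\begin{align}
\Big|\int\psi\,Y|\nu|^2\Big|&\lesssim\int\big(\psi\gamma+|\nu|[\psi]\big)\frac\gamma f,\label{ibp1}\\
\Big|\int\psi\Big(\frac{f\,Yf}{|\nabla f|^2}\Delta g+Yg\Big)\Big|&\lesssim\int\big(\psi\gamma+[\psi]\big)\frac{[g]}f.\label{ibp2}
\end{align}
\end{lem}
\begin{proof}
Put $a=1/Yf$ and $Z_j=X_j-\nu_jY$. For $\phi\in C_c^\infty(U)$ let $\mathcal R(\phi,F)=\int([\phi]+|\phi|\gamma)F/f$. Note that $\mathcal R(a\phi,F)\lesssim\mathcal R(\phi,F)$.

Let $\deg T=k$. Write $f^{k-1}=aY(f^k)/k$, integrate by parts in $Y$, commute $Y$ and $T$, and integrate by parts in $T$. This gives
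\[
\int\phi f^{k-1}(Tg-a\,Tf\,Yg)=\frac1k\int f^k\big(T(a\phi)Yg-Y(a\phi)Tg\big)-\frac1k\int a\phi f^k[Y,T]g.
\]
The first integral on the right is $O(\mathcal R(\phi,[g]))$. For $k\ge2$ so is the term containing $Tf$. Since $[Y,T]=0$ for $k=s$, downward induction yields
\begin{equation}\label{tang}
\Big|\int\phi f^{k-1}Tg\Big|\lesssim\mathcal R(\phi,[g])\quad(k\ge2),\qquad\Big|\int\phi Z_jg\Big|\lesssim\mathcal R(\phi,[g]).
\end{equation}
For $k\ge2$ we also have
\[
(k-1)\int\phi f^{k-2}Tf=-\int Y(a\phi)f^{k-1}Tf-\int a\phi f^{k-1}\big(TYf+[Y,T]f\big).
\]
By \eqref{tang} with $g=Yf$ and another downward induction, this is $O(\mathcal R(\phi,\gamma))$. Now \eqref{ibp1} follows from $Y\nu_j=aZ_j(Yf)+a[Y,X_j]f$ by taking $\phi=2\psi a\nu_j$.

For \eqref{ibp2} put $b=Yf/|\nabla f|^2$. Then $\int\psi bf\Delta g=-\int\psi b\nabla f\cdot\nabla g+O(\mathcal R(\psi,[g]))$, and $b\nabla f\cdot\nabla g=Yg+\sum_jb\,X_jf\,Z_jg$. Apply \eqref{tang}.
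\end{proof}

\section{Carleson estimates and approximation from the geometric lemma}

In this section we assume (a) and prove (b), (c), (d) and Corollary~\ref{cor}(2). We use a corona decomposition in the spirit of~\cite{ds,hmm}. Extending by zero, we regard harmonic functions as defined in $\G\setminus E$. The sets $U_I=\{x\in B(z_I,5\ell(I)):d_E(x)>\ell(I)/4\}$ have bounded overlap and cover $\{0<d_E<\diam E\}$.

\subsection{The trees}
Fix a large $K$, and let $L_I$ realize $\beta(z_I,K\ell(I))$. Let $h$ be harmonic with $|h|\le1$, and put
\[
\theta_I=\beta(z_I,K\ell(I))+\sup\{d_E|\nabla h|(x):x\in B(z_I,K\ell(I)),\ d_E(x)\ge\ell(I)/K\}.
\]
\emph{Assume that $\theta_I^2$ is Carleson.} This is true for $h=0$. Once (b) is proved in $\G\setminus E$, it is true for every $h$, by interior estimates.

Let $0<\ep_1\ll\ep\ll1$. Call $I$ \emph{bad} if $\theta_I>\ep_1$. We also declare bad the cube $E$, if $E$ is bounded, and otherwise the cubes with $\ell(I)\ge\max(1,d(\xi_0,I))$, for a fixed $\xi_0\in E$. The bad cubes form a Carleson family, and every cube lies in one. If $I$ is not bad, regularity gives
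\begin{equation}\label{sup}
|L_I|\lesssim\ep_1^{2/(q+2)}\ell(I)\quad\text{on }E\cap B(z_I,K\ell(I)/2).
\end{equation}

Given a cube $R$ which is not bad, put $Y=\nabla L_R$ and choose the signs so that $YL_I\ge0$. Write $h_I^\pm=h(z_I^{\pm\ell(I)})$. Descending from $R$, we stop at $I$ if $I$ is bad, or else if
\[
|\nabla L_I-Y|>\ep\quad\text{or}\quad\max_\pm|h_I^\pm-h_R^\pm|>\ep.
\]
Let $\mathcal S(R)$ be the family of stopping cubes which are not bad. The \emph{tree} $\T(R)$ with \emph{top} $R$ consists of the subcubes of $R$ lying in no stopping cube. We start trees at the non-bad children of bad cubes and, recursively, at the cubes of $\mathcal S(R)$. These trees partition the non-bad cubes. Put $\Theta(R)=\sum_{I\in\T(R)}\theta_I^2\sigma(I)$.

Fix $R$ and $0<\tau<\ell(R)$. All estimates below are uniform in $\tau$, which we eventually send to $0$. Put
\[
D(x)=\inf\{\ell(I)+d(x,I):I\in\T(R),\ \ell(I)\ge\tau\}\ \ge\ \max(\tau,d_E(x)).
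\]
Call $I\in\T(R)$ \emph{adapted} to $x$ if $d(x,I)\lesssim\ell(I)\approx D(x)$, with constants fixed before $K$. Each point of $B^*=B(z_R,20\ell(R))$ has an adapted cube. Let $\theta(x)\le\ep_1$ be the maximum of $\theta_I$ over the cubes adapted to $x$.

Take a Whitney partition $\{\phi_j\}$ for $D$. Let $I_j=R$ if $D(x_j)\ge\ell(R)$, and let $I_j$ be adapted to $x_j$ otherwise. Put $f=\sum\phi_jL_{I_j}$. By Lemma~\ref{planes}, $|\nabla f-Y|\lesssim\ep$ everywhere. Moreover, if $I$ is adapted to $x\in B^*$, then the derivatives of $f-L_I$ of degree $k\ge0$ at $x$ are $O(\theta D^{1-k})$.

Let $\rho$ regularize $c_0D$. By \eqref{sup}, on $B^*\cap\{|f|\ge\rho/2\}$ we have $|f|\approx d_E\approx D$. There Lemma~\ref{ibp} applies to $(\pm f,\pm Y)$, with $\gamma+[h]\lesssim\theta$. Put $\chi_\pm=\chi(\pm f/\rho)$ and $\psi_\pm=\zeta\chi_\pm$, where $\zeta$ is a standard cutoff in $B^*$ equal to $1$ on $B(z_R,10\ell(R))$. By \eqref{reg}, $\pm Y\chi_\pm\ge0$. Also, the layer $\mathcal L=\{|f|\le3\rho\}$ meets each line in a segment whose length is comparable to the values of $D$ on it. Hence
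\begin{equation}\label{layer}
\int_{\mathcal L\cap B(x,r)}\frac1D\lesssim r^q\ \text{ for all }x,r,\qquad\int\frac{[\psi_\pm]}D\lesssim\sigma(R),\qquad\int_{B^*}\frac{\theta^2}D\lesssim\Theta(R).
\end{equation}

\begin{lem}\label{tops}
If $\ep_1$ is small in terms of $\ep$, then the tops form a Carleson family.
\end{lem}
\begin{proof}
Put $F_\pm=|\nu|^2+(h-h_R^\pm)^2$. Let $I\in\mathcal S(R)$ with $\ell(I)\ge\tau$. Each cube of the tree contains $I$ or misses it, so $D(z_I)\approx\ell(I)$. Thus the balls $B_I=B(z_I,D(z_I)/2)$ have bounded overlap.

On $B_I\cap\operatorname{supp}\chi_\pm$ we have $|\nabla f-\nabla L_I|+|h-h_I^\pm|\lesssim\ep_1$. For the first term, compare $L_I$ with the affine function of the parent of $I$. For the second, integrate $\nabla h$ along a line to height $\pm C\ell(I)$, across, and back to $z_I^{\pm\ell(I)}$. So $F_\pm\gtrsim\ep^2$ there for one of the signs. On each line meeting $B(z_I,\rho(z_I)/2)$, the function $\chi_\pm$ passes from $0$ to $1$ within $B_I$. Therefore
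\[
\ep^2\sum_{I\in\mathcal S(R),\,\ell(I)\ge\tau}\sigma(I)\lesssim\sum_\pm\Big|\int\zeta F_\pm Y\chi_\pm\Big|\le\sum_\pm\Big(\Big|\int\psi_\pm YF_\pm\Big|+\int\chi_\pm F_\pm|Y\zeta|\Big).
\]
By \eqref{ibp1}, by \eqref{ibp2} with $g=(h-h_R^\pm)^2$, and by \eqref{layer}, the first integral on the right is $O(\Theta(R)+\ep_1\sigma(R))$. Chaining through the ancestors of an adapted cube gives $F_\pm^{1/2}\lesssim\ep_1(1+\log^+(\ell(R)/d_E))$ on $B^*\cap\operatorname{supp}\chi_\pm$. Since $|B^*\cap\{d_E<t\ell(R)\}|\lesssim t\ell(R)^Q$, the second integral is $O(\ep_1^2\sigma(R))$. Thus
\[
\sum_{I\in\mathcal S(R)}\sigma(I)\le\tfrac12\sigma(R)+C\ep^{-2}\Theta(R).
\]
Inside a cube $J$, every top is a maximal top in $J$, or a child of a bad cube in $J$, or belongs to $\mathcal S(R)$ for a top $R\subset J$. Sum over the tops in $J$ above a fixed small size and absorb the term with $\frac12$.
\end{proof}

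\subsection{Proof of (b)}
Build the trees with $h=0$. Let $H$ be harmonic with $|H|\le1$, and put $X=\int\psi_\pm|\nabla H|^2D<\infty$. Interior estimates bound $[H]^2(x)$ by a constant, and also by a constant times the mean of $D^2|\nabla H|^2$ over $B(x,\rho(x)/10)$. On this ball $\psi_\pm$ oscillates by $O(\mathbf 1_{\mathcal L}(x)+D(x)/\ell(R))$. Hence $\int\psi_\pm[H]^2/D\lesssim X+\sigma(R)$. Now \eqref{ibp2} with $g=H^2$ and \eqref{layer} give
\[
X\lesssim\sigma(R)+\Theta(R)^{1/2}(X+\sigma(R))^{1/2},
\]
so $X\lesssim\sigma(R)$. If $I\in\T(R)$ and $\ell(I)\ge\tau$, then on $U_I$ we have $d_E\approx D$ and $|\nabla H|^2d_E\lesssim1/D$, and $\psi_++\psi_-=1$ on $U_I\setminus\mathcal L$. Using \eqref{layer} on $\mathcal L$, we obtain
\[
\sum_{I\in\T(R)}\int_{U_I}|\nabla H|^2d_E\lesssim\sigma(R).
\]
A bad cube $I$ contributes $O(\sigma(I))$. Given $J$, add it to the bad cubes and apply Lemma~\ref{tops}. This gives $\sum_{I\subset J}\int_{U_I}|\nabla H|^2d_E\lesssim\sigma(J)$, which is (b).

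\subsection{Proof of (c) and (d)}
Now build the trees with the given $h$. Call $I$ \emph{exceptional} in each of the following cases:
\begin{itemize}
\item[(i)] $I$ is bad;
\item[(ii)] $I\in\T(R)$ and $U_I$ meets $\{|L_I|<c_0\ell(I)/100\}$;
\item[(iii)] $I\in\T(R)$ and $U_I$ meets some $U_{I'}$ with $I'\notin\T(R)$.
\end{itemize}
These cubes form a Carleson family. Indeed, fix a cube $J\supset I$. In case (ii) the layer $\mathcal L$ of the tree contains a ball of radius $\approx\ell(I)$ near $I$, on which $D\approx\ell(I)$. By \eqref{layer}, such cubes of $\T(R)$ have total measure $O(\min(\sigma(R),\sigma(J)))$, and Lemma~\ref{tops} applies. In case (iii), either $I'\not\subset J$, or some top or bad cube in $J$ contains exactly one of $I,I'$. Let $J'$ be $J$ or that cube, respectively. Then $I$ is within $C\ell(I)$ of $J'$, and either $\ell(I)\approx\ell(J')$, or $I$ is smaller than $J'$ and within $C\ell(I)$ of $E\setminus J'$. By small boundaries, such cubes have total measure $O(\sigma(J'))$. Sum over $J'$.

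Grouping a Whitney partition for $d_E$, we find $0\le\phi_I\in C_c^\infty(U_I)$ with $|\nabla\phi_I|\lesssim1/\ell(I)$ and $\sum\phi_I\le1$, with equality on $\{0<d_E<\diam E\}$. Put $g_I=h$ for exceptional $I$. For the other $I\in\T(R)$ put $g_I=h_R^\pm$ on $U_I\cap\{\pm L_I>0\}$. Then
\[
\varphi=h+\sum_I\phi_I(g_I-h)
\]
is smooth and $|\varphi-h|\le2\ep$. In $\{0<d_E<\diam E\}$ we have $|\nabla\varphi|\lesssim1/d_E$, and $\varphi$ is constant near every point which lies in no exceptional $U_I$. This proves (c).

A path in $\Gamma_\alpha(\xi)\cap B(\xi,r)$ with $\operatorname{osc}h>4\ep$ must meet an exceptional $U_I$, and it does so at distance $\approx_\alpha\ell(I)$ from $\xi$. Hence $\mathcal N_{\alpha,4\ep,r}h\lesssim_\alpha\sum\mathbf 1_{B(z_I,C_\alpha\ell(I))}$, the sum being over exceptional $I$ with $\ell(I)\lesssim r$. This proves (d).

Finally, almost every point of $E$ lies in only finitely many tops and bad cubes. So it lies in a top $R$ all of whose subcubes containing it belong to $\T(R)$. For two such points $x,z$ with the same $R$, apply \eqref{sup} to a cube $I\ni x$ of the tree with $\ell(I)\approx d(x,z)$. We get $|y(x)-y(z)|\lesssim\ep\,d(x,z)$. Thus (a) implies the conclusion of Corollary~\ref{cor}(2).

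\section{The free boundary alternative}

This section proves Theorem~\ref{key}.

\subsection{Barriers and the linearized problem}
Call $u$ \emph{$\ep_0$-flat} if it is admissible near $\overline B(0,1/\ep_0)$, satisfies $u\ge y-\ep_0$ on this ball, and $u(\exp Y)\le1+\ep_0$.

\begin{lem}\label{hopf}
For each $\ep_0>0$ there are $r\in(0,\ep_0)$ and $c>0$ with the following property. If $B(0,1)$ is a $1$-ball for $u$ with $L=y$, then $u_r=r^{-1}u\circ\delta_r$ is $\ep_0$-flat or $B(0,c)$ is a $(1+c)$-ball.
\end{lem}
\begin{proof}
We have $u_r\ge\phi:=y-r\|x\|^2$ in $B(0,1/r)$. For small $r$ we may therefore assume $u_r(\exp Y)>1+\ep_0$. Let $\zeta\ge0$ be smooth, equal to $0$ on $B(0,1/2)$ and to $1$ on $\partial B(0,1)$. For a small fixed $t$ and all small $r$, the function $b=\phi+\phi^2/t-2t\zeta$ satisfies $\Delta b\ge1$ in $U=B(0,1)\cap\{0<\phi<t\}$. Moreover $b\le2t$ on $\partial U$, and $b\le0$ on $\partial U\setminus\{\phi=t\}$.

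Harnack's inequality for $u_r-y+Cr$ gives $u_r-\phi\ge2tc_1$ on $\partial U\cap\{\phi=t\}$, with $c_1\approx\ep_0$, if $r\ll\ep_0$. As $|\Delta\phi|\lesssim r$, the maximum principle gives $u_r\ge\phi+c_1b$ in $U$. Hence $u_r\ge(1+c_1)\phi$ in $B(0,t/2)$.
\end{proof}

Let $v$ be harmonic in $\G_+$ and, on bounded sets, dominated by a power of $1/y$. Then $Yv(\cdot,t)$ converges as $t\to0$ to a distribution $\partial v$ on $W$. This fact and the next two propositions are proved in the Appendix.

\begin{prop}\label{liou}
Let $v$ be harmonic in $\G_+$, with $\int_{B(0,R)\cap\G_+}|v|=O(R^{Q+3/2})$ for $R\ge1$. If $\partial v$ is constant, then $v$ is affine.
\end{prop}

Let $\mathcal K_\ep$ be the class of functions $v$ on $B(0,1/\ep)$ such that $y+\ep v$ is admissible, $v(x)\ge-|x|$, and $v(\exp Y)\le1$.

\begin{prop}\label{comp}
Let $v_k\in\mathcal K_{\ep_k}$ with $\ep_k\to0$.
\begin{itemize}
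\item[(1)] A subsequence converges in $C^\infty_{loc}(\G_+)$ to a harmonic $v$. On $B(0,R)$ we have $|v|\le C_Ry^{-C}$, and $\int_{W\cap B(0,R)}|v(w,t)|\ud w\le C_R$ for $0<t\le R$.
\item[(2)] Suppose that $\eta_k\to0$ and that $y+\ep_kv_k$ has no $(1+\eta_k\ep_k)$-ball of radius $\eta_k$ centred in $B(0,1/\eta_k)$. Then, for $0\le\Psi\in C_c^\infty(W\cap B(0,R))$ and $0<t\le1$,
\[
\langle Yv(\cdot,t),\Psi\rangle\le C_R\,t\,\|\Psi\|_{C^2}.
\]
If in addition $v$ is constant, then $\liminf_k\inf_{B(0,R)}v_k\ge v$ for every $R$.
\end{itemize}
\end{prop}

\subsection{Proof of Theorem~\ref{key}}
We choose small parameters in the order
\[
\vartheta,\quad1/M,\quad\kappa,\quad\eta,\quad\ep,\quad\ep_0,
\]
each sufficiently small in terms of its predecessors. Until the end of Claim 6, implicit constants do not depend on them. We write $o(1)$ for quantities which tend to $0$ with $\ep_0$, uniformly in $u$ and $\tau$.

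By scaling and Lemma~\ref{hopf}, we may assume that $m=1$, that $u$ is $\ep_0$-flat, and that $\tau\le\ep_0$. It suffices to find balls in $B(0,20)$ which satisfy the two inequalities of the theorem with $r=1$, each being a $(1+c)$-ball or of radius at most $\tau$.

\smallskip
\emph{The graph.} Put
\[
v=\frac{u-y}{\ep},\qquad V(x)=\min_{|z|\le1/\ep_0}\big(v(z)+d(x,z)\big),\qquad f=y+\ep V,\qquad\Sigma=\{f=0\},
\]
and $\Sigma_R=\Sigma\cap B(0,R)$. The function $V$ is $1$-Lipschitz. In $B(0,1/\ep_0)$ we have $u\ge f$, so $v$ is harmonic where $f>0$. Each line meets $\Sigma$ exactly once. If $p\in\Sigma$, a line meeting $B(p,r)$ meets $\Sigma$ in $B(p,\frac52r)$. So the measure $\mu$ induced on $\Sigma$ by $\mathrm dw$ satisfies $\mu(B(p,r))\approx r^q$, and $\mathrm dx=\mathrm d\mu(p)\ud t$ for $x=p^t$.

For $p\in\Sigma_{1/\ep}$ let $z(p)$ realize the minimum in $V(p)$. With $\sup\emptyset=0$, define
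\[
r_*(p)=\max\Big(d(p,z(p)),\ \sup\{0<r\le1/\ep:v(p^r)-V(p)>r\}\Big).
\]
We have $v\ge-o(1)$, and by Harnack's inequality $v\to0$ in $C^\infty_{loc}(\G_+)$ as $\ep_0\to0$. Hence $-o(1)\le V\le y^-+o(1)$ on bounded sets. Thus $V$, $y$ and $r_*$ are $o(1)$ on $\Sigma_{1/\ep}$. Next, $v(z(p))=V(p)-d(p,z(p))$ and $v\ge V$. Whichever term realizes $r=r_*(p)>0$, it follows that
\begin{equation}\label{jump}
\max\big(v(p^r),v(p^{r/2})\big)\ge v(z(p))+r/2.
\end{equation}
Put $\rho_0(x)=\sup_{p\in\Sigma_{1/\ep}}(r_*(p)-c_0d(x,p))^+$, and let $\rho$ regularize $\rho_0+\tau$. Then $\sup\rho=o(1)$. For $p\in\Sigma_{1/\ep}$ and $\rho(p)\le r\le1/\ep$,
\[
v_{p,r}(x):=\frac{v(p\,\delta_rx)-V(p)}r\quad\text{belongs to }\mathcal K_\ep,\qquad y+\ep v_{p,r}=\frac{u(p\,\delta_r\,\cdot\,)}r.
\]
By Proposition~\ref{comp}(1), $v_{p,r}$ and its derivatives are uniformly bounded on any fixed compact subset of $\G_+$ when $\ep$ is small. For $\ep$ small in terms of $\kappa$, also
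\begin{equation}\label{slice}
\int_{W\cap B(0,10)}|v_{p,r}(w,t)|\ud w\lesssim1,\qquad\kappa/10\le t\le10.
\end{equation}
For $r\ge\rho(p)$ let $b(p,r)$ be the distance from $v_{p,r}$ to the affine functions in $L^\infty(B(\exp Y,\frac12))$. For $r<\rho(p)$ let $b(p,r)=1$. Put
\[
A(p,r)^2=r^{-Q}\int_{B(p,r)}\int_0^rb(p',t)^2\ud t\ud\mu(p').
\]
Then $b,A\lesssim1$.

Choose $p_j\in\Sigma$ and $\rho_j=\rho(p_j)$ so that the balls $B_j=B(p_j,\rho_j)$ cover $\Sigma$ and the $20B_j$ have bounded overlap. Finally, put $\psi=\chi(f/(\kappa\rho))$. On the line through $p\in\Sigma$, the function $\psi$ passes from $0$ to $1$ within the layer
\[
\mathcal L=\{p^t:p\in\Sigma,\ \kappa\rho(p)/2\le t\le3\kappa\rho(p)\}.
\]

\claim{Claim 1} \emph{For $p\in\Sigma_{30}$ and $\rho(p)\le r\le1/\kappa$ there is an affine $L$ with $|\nabla L|\lesssim1$ such that, with $A=A(p,Cr)$ and for $0<t_0\le r$,}
\begin{gather}
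\int_{B(p,r)}(\rho+|V-L|)^2\ud\mu\lesssim r^{q+2}A^2,\label{c1a}\\
\int_{B(p,r)}\int_0^{t_0}(\psi|v-L|)(x^t)\ud t\ud\mu(x)\lesssim t_0r^QA,\label{c1b}\\
\int_{B(p,r)}\int_0^\infty\Big(\mathbf 1_{\mathcal L}\frac{|v-L|}\rho\Big)(x^t)\ud t\ud\mu(x)\lesssim\kappa r^QA.\label{c1c}
\end{gather}

Let $K$ be a large constant. Choose $p'\in\Sigma\cap B(p,r)$ and $t'\in[Kr,(K+1)r]$ with $b(p',t')\lesssim A$. This gives $L$ with $|v-L|+r|\nabla(v-L)|\lesssim rA$ on $B((p')^{t'},t'/4)$. By \eqref{conj}, this ball contains $x^{Kr}$ for every $x\in\Sigma\cap B(p,r)$. For $t\ge\rho(x)$ we have $|YYv(x^t)|\lesssim b(x,t)/t$. Taylor's formula along the line gives
\[
|v-L|(x^t)\lesssim g(x):=rA+\int_0^{Kr}b(x,t'')\ud t'',\qquad\rho(x)\le t\le Kr.
\]
Also $\rho(x)\le g(x)$ and $|v(x^{\rho(x)})-V(x)|\le\rho(x)$. So $\rho+|V-L|\lesssim g$ on $\Sigma\cap B(p,r)$. By Cauchy--Schwarz, $\int_{B(p,r)}g^2\ud\mu\lesssim r^{q+2}A^2$. This proves \eqref{c1a}, and bounds the part $t\ge\rho(x)$ of \eqref{c1b}.

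For $x\in B_j$ and $t<\rho(x)$ we have $|v-L|(x^t)\le|v(x^t)-V(p_j)|+Cg(x)$ and $y(x^t)-y(p_j)=t+O(\ep\rho_j)$. By \eqref{slice}, the integral of $|v(x^t)-V(p_j)|$ over $x\in\Sigma\cap B_j$ and $\kappa\rho(x)/2\le t\le\min(t_0,\rho(x))$ is $O(t_0\rho_j^{q+1})$. The sum of the relevant $\rho_j^{q+1}$ is $O(r^QA)$. This gives \eqref{c1b}. Taking $t_0\approx\kappa\rho_j$ on $B_j$ gives \eqref{c1c}.

\smallskip
\emph{The flux.} Extend each $\Psi\in C^\infty(W)$ to be constant on lines. Then $\Psi_{p,r}(x)=\Psi(\delta_{1/r}(p^{-1}x))$ is also constant on lines. Put
\[
\lambda(\Phi)=\int\Phi\,\nabla v\cdot\nabla\psi\ud x,\qquad\lambda_{p,r}(\Psi)=r^{-q}\lambda(\Psi_{p,r}).
\]

\claim{Claim 2} \emph{Let $\Psi\in C_c^\infty(W\cap B(0,R))$ with $\|\Psi\|_{C^2}\le1$. For $p\in\Sigma_{30}$, $\rho(p)\le r\le1$ and $C_R\kappa\le t\le1$,}
\[
\big|\lambda_{p,r}(\Psi)-\langle Yv_{p,r}(\cdot,t),\Psi\rangle\big|\lesssim_R t\,A(p,C_Rr)+\ep\Big|\int_W\Psi\Big|.
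\]

Rescale so that $p=0$, $r=1$ and $V(p)=0$. Take $L$ from Claim 1 for a radius large in terms of $R$. On $\operatorname{supp}\Psi$ we have $\psi=1$ near $\{y\ge t\}$. Integrate $\psi\Psi\Delta v=0$ by parts over $\{y<t\}$, using $Y\Psi=0$. The difference to be estimated equals
\[
-\int_{y<t}\psi\nabla\Psi\cdot\nabla v=\int_{y<t}(v-L)(\psi\Delta\Psi+\nabla\psi\cdot\nabla\Psi)-\int_{y<t}\psi\nabla\Psi\cdot\nabla L.
\]
Since $|\nabla'f|\le\ep\le\kappa$, we have $|\nabla\psi\cdot\nabla\Psi|\lesssim_R\mathbf 1_{\mathcal L}/\rho$. So the first integral on the right is $O_R(tA)$, by \eqref{c1b} and \eqref{c1c}.

In the last integral replace $\psi$ by $\mathbf 1_{\{y+\ep L>0\}}$. On the line through $x\in\Sigma$ these functions differ on a set of length $O(\kappa\rho(x)+\ep|V-L|(x))$. By \eqref{c1a} the error is $O_R(\kappa A)$. Finally, the divergence theorem gives
\[
\int_{\{y<t,\ y+\ep L>0\}}\nabla\Psi\cdot\nabla L=-\frac{\ep|\nabla'L|^2}{1+\ep YL}\int_W\Psi,
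\]
which proves the claim.

\smallskip
Fix a sequence $\Psi^1,\Psi^2,\dots$ which is dense among the test functions on $W$ of integral zero. Put
\[
\tilde A(p,r)^2=\sum_{k\ge0,\ 2^kr\le1}2^{-k}A(p,2^kr)^2.
\]

\claim{Claim 3} \emph{If $M$ is large in terms of $\vartheta$, then for $p\in\Sigma_{30}$ and $\rho(p)\le r\le\kappa$,}
\[
b(p,r)\le\vartheta\tilde A(p,r)+M\sum_{i\le M}|\lambda_{p,r}(\Psi^i)|.
\]

Otherwise there are counterexamples with $M\to\infty$, and hence with $\kappa,\ep,r\to0$. By \eqref{c1b}, for $1\le R\le c/r$ there are affine $L_R$ with
\[
\int_{B(0,R)}\psi(p\,\delta_rx)|v_{p,r}-L_R|\ud x\lesssim R^{Q+1}A(p,CRr)\lesssim R^{Q+3/2}\tilde A(p,r).
\]
Comparing $L_R$ with $L_{2R}$ and summing, we may replace $L_R$ by $L_1$ in the resulting bound. The rescaled $\psi$ is eventually $1$ on each compact subset of $\G_+$. So a subsequence of $(v_{p,r}-L_1)/\tilde A(p,r)$ converges in $C^\infty_{loc}(\G_+)$ to a harmonic function $H$, which has the growth required in Proposition~\ref{liou}.

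The ratios $b/\tilde A$ converge to a finite limit, which is at least $\vartheta$. Thus $H$ is not affine, and $\lambda_{p,r}(\Psi^i)/\tilde A\to0$ for every $i$. Claim 2 gives $|\langle YH(\cdot,t),\Psi^i\rangle|\le C_it$. Hence $\partial H$ annihilates all test functions of integral zero, so it is constant. This contradicts Proposition~\ref{liou}.

\smallskip
\emph{Local fluxes.} Take a partition of unity $\{\phi_j\}$ which is constant on lines, with $\phi_j$ supported on the lines meeting $2B_j$ and $\phi_j\gtrsim1$ on $B_j$. We can arrange that $\phi_j=\Psi_{p_j,\rho_j}$, with $\Psi$ ranging over a bounded subset of $C_c^\infty(W)$. For $p_j\in\Sigma_{30}$ put
\[
a_j=\rho_j^{-q}\sup\big\{|\lambda(\phi_j\Psi_{p_j,\rho_j})|:\|\Psi\|_{C^2}\le1\big\}.
\]
Claim 2 with $t=1$ gives $a_j\lesssim1$. Fix $\Psi\in C_c^\infty(W)$ and let $r\ge\rho(p)$. If the supports of $\phi_j$ and $\Psi_{p,r}$ meet, then $d(p,p_j)+\rho_j\lesssim_\Psi r$. By rescaling,
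\begin{equation}\label{freeze}
|\lambda(\phi_j\Psi_{p,r})-\Psi_{p,r}(p_j)\lambda(\phi_j)|\lesssim_\Psi a_j\rho_j^{q+1}/r.
\end{equation}

\claim{Claim 4} \emph{For $1\le R\le20$,}
\[
\int_{\Sigma_R}\int_{\rho(p)}^1b(p,r)^2\frac{\mathrm dr}r\ud\mu(p)\lesssim\vartheta^2+C_M\sum_{p_j\in\Sigma_{R+2}}a_j^2\rho_j^q.
\]
\emph{The same integral with $A$ in place of $b$ is at most $C_M$.}

Let $\zeta\ge0$ be $1$-Lipschitz, equal to $1$ on $B(0,R)$ and to $0$ off $B(0,R+1)$. Let $\|\cdot\|_*$ be the $L^2$ norm for the measure $\zeta(p)\ud\mu(p)\ud r/r$ on $\{\rho(p)\le r\le1\}$. Then $\|b\|_*<\infty$, because $\rho\ge\tau$. For $p'\in B(p,r)$ we have $\zeta(p)\le\zeta(p')+r$ and $\rho(p')\le2r$. Fubini's theorem gives
\[
\|\tilde A\|_*^2\lesssim\|A\|_*^2\lesssim\int_{\Sigma_{R+2}}\int_0^1b(p',t)^2\int_{\max(t,\rho(p')/2)}^1\frac{\zeta(p')+r}{r^2}\ud r\ud t\ud\mu(p')\lesssim\|b\|_*^2+1.
\]
With sums over $p_j\in\Sigma_{R+2}$, put $a=\sum a_j\mathbf 1_{5B_j}$ and $F=\sum\lambda(\phi_j)\phi_j/\int\phi_j\ud\mu$. Then $|F|\lesssim a$ on $\Sigma$. For $\Psi=\Psi^i$, $i\le M$, and $\rho(p)\le r\le\kappa$, estimate \eqref{freeze} gives
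\[
\lambda_{p,r}(\Psi)=r^{-q}\int\Psi_{p,r}F\ud\mu+O_M\Big(r^{-q}\int_{B(p,C_Mr)}\frac{a\rho}r\ud\mu\Big).
\]
On $\Sigma$ the function $\Psi_{p,r}$ is supported in $B(p,C_Mr)$, is $C_M/r$-Lipschitz, and has $\mu$-integral zero. Hence $|\int\Psi_{p,r}\Psi_{p',r'}\ud\mu|\lesssim_M(r'/r)(r')^q$ for $r'\le r$, and this integral vanishes unless $d(p,p')\lesssim_Mr$. By Schur's test the first term has norm $O_M(\|a\|_{L^2(\mu)})$. So does the second, by Cauchy--Schwarz and Fubini, since $\rho\lesssim_Mr$ on $B(p,C_Mr)$.

For $\kappa\le r\le1$ we have $b=o(1)$. Claim 3 now gives
\[
\|b\|_*^2\lesssim\vartheta^2(\|b\|_*^2+1)+C_M\|a\|^2_{L^2(\mu)}+o(1),
\]
and Claim 4 follows by absorption.

\smallskip
Call $j$ \emph{steep} if $B(p_j,\rho_j/\eta)$ contains the centre of a $(1+\eta\ep)$-ball of radius $\eta\rho_j$. In the next two claims we assume
\begin{equation}\label{few}
\sum_{j\text{ steep},\ p_j\in\Sigma_{10}}\rho_j^q\le\kappa.
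\end{equation}

\claim{Claim 5} \emph{Under \eqref{few},}
\[
\sum_{p_j\in\Sigma_4}a_j\rho_j^q\lesssim\kappa,\qquad\int_{\Sigma_{1/3}}\ \min_{\rho(p)\le t\le5\rho(p)}|\nabla'v(p^t)|^2\ud\mu(p)\lesssim\vartheta.
\]

Suppose $j$ is not steep, and let $t=C\kappa$. If $\eta,\ep$ are small in terms of $\kappa$, compactness shows that the inequality of Proposition~\ref{comp}(2) holds for $v_{p_j,\rho_j}$ at this height, with a doubled constant. By Claim 2, $\lambda(\phi_j(1\pm\Psi_{p_j,\rho_j}))\le C\kappa\rho_j^q$ whenever $\|\Psi\|_{C^2}\le1$. That is,
\begin{equation}\label{sign}
a_j\rho_j^q\le-\lambda(\phi_j)+C\kappa\rho_j^q.
\end{equation}
For steep $j$ the same holds with $C$ in place of $C\kappa$.

Let $\bar p\in\Sigma$ lie on the line through $0$. Fix $0\le\Psi\in C_c^\infty(W\cap B(0,6))$ equal to $1$ on $W\cap B(0,5)$. Since $v\to0$ in $C^\infty_{loc}(\G_+)$, Claim 2 with $t=C\kappa$ gives $\lambda(\Psi_{\bar p,1})=O(\kappa)$. By \eqref{freeze}, $\sum_j\Psi_{\bar p,1}(p_j)\lambda(\phi_j)=O(\kappa)+o(1)$. Multiply \eqref{sign} by $\Psi_{\bar p,1}(p_j)$, sum, and use \eqref{few}. This gives the first estimate. Consequently, the integral $S$ of $b^2$ in Claim 4 with $R=1$ is $O(\vartheta^2)$.

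Now apply Lemma~\ref{ibp} to the function $u$ on $U=\{p^t:p\in\Sigma_2,\ \rho(p)<t<2\}$. There
\[
u(p^t)=t(1+O(\ep)),\qquad|\nu|\approx\ep|\nabla'v|\lesssim\ep,\qquad\gamma\lesssim\ep\,b(p,t).
\]
Along each line, $\psi_1=\chi(u/(2\rho))$ increases from $0$ to $1$ within $\frac32\rho(p)\le t\le5\rho(p)$, and $[\psi_1]\lesssim1$. Take $0\le\zeta\in C_c^\infty(B(0,3/4))$ equal to $1$ on $B(0,1/2)$. By \eqref{ibp1} and Cauchy--Schwarz,
\[
\int_U\zeta|\nu|^2Y\psi_1=-\int_U\zeta\psi_1Y|\nu|^2-\int_U\psi_1|\nu|^2Y\zeta\lesssim\ep^2\big(S+S^{1/2}+o(1)\big).
\]
For the last integral we used that $\nabla v$ is bounded in $U$ and tends to $0$ locally uniformly in $\G_+$. The second estimate follows.

\claim{Claim 6} \emph{Under \eqref{few}, and if $\vartheta$ is small enough, $\mu(\Sigma_{1/4}\cap\{\rho_0>\tau\})\le\frac12\mu(\Sigma_{1/4})$.}

Suppose that this fails along a sequence with $\vartheta\to0$. If $x\in\Sigma_{1/4}$ and $\rho_0(x)>\tau$, choose $p^*$ with
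\[
r_*(p^*)-c_0d(x,p^*)>\rho_0(x)-\tau/2.
\]
Then $x\in B(p^*,r_*(p^*)/c_0)$, $r_*(p^*)>\tau/2$ and $\rho_0(p^*)\le r_*(p^*)+\tau/2$. So $\rho\approx r_*(p^*)$ on $B(p^*,r_*(p^*))$. By Vitali's lemma, the union of these last balls has $\mu$-measure $\gtrsim1$.

By Claim 5, \eqref{few} and the weak type inequality, one of them contains a point $p\in\Sigma$ with two properties. First, $|\nabla'v(p^t)|^2\le\vartheta^{1/2}$ for some $t\in[\rho(p),5\rho(p)]$. Second, the Hardy--Littlewood maximal function, with respect to $\mu$, of
\[
\sum_{p_j\in\Sigma_4}(a_j+\mathbf 1_{\{j\text{ steep}\}})\mathbf 1_{B_j}
\]
is at most $\kappa^{1/2}$ at $p$.

Let $\bar v$ be a limit of $v_{p,\rho(p)}$, as in Proposition~\ref{comp}(1). The maximal function bound and \eqref{freeze} give $\lambda_{p,\rho(p)}(\Psi)\to0$ for every test function $\Psi$. So $\partial\bar v=0$ by Claim 2. Claim 1 with $A\lesssim1$ gives $\int_{B(0,R)\cap\G_+}|\bar v|\lesssim R^{Q+1}$. By Proposition~\ref{liou}, $\bar v$ is affine with $Y\bar v=0$. As $\nabla'\bar v$ vanishes at a point, $\bar v$ is constant.

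The maximal function bound also shows that no $j$ with $p\in B_j$ is steep. Hence Proposition~\ref{comp}(2) applies, with $2\eta$ in place of $\eta$, and
\[
\liminf\ \inf_{B(0,R)}v_{p,\rho(p)}\ge\bar v\quad\text{for all }R.
\]
But \eqref{jump} at $p^*$ says that the value of $v_{p,\rho(p)}$ at some point of a fixed compact subset of $\G_+$ exceeds its value at some point of a fixed ball by a fixed positive amount. This is a contradiction.

\claim{Conclusion of the proof} All parameters are now fixed, and constants may depend on them.

Let $p\in\Sigma_{11}$ and $\rho(p)\le r\le1$. Take $L$ from Claim 1 with radius $3r$, and put $P=(y+\ep L)/|\nabla(y+\ep L)|$. Then $|P|\le|V-L|$ on $\Sigma$, and $|P|\lesssim r$ on $B(p,r)$. For $t>0$, the set
\[
\{x\in E\cap B(p,r):|P(x)|>t,\ d(x,\Sigma)<ct\}
\]
is covered by balls of radius $3ct$ with $ct$-separated centres on $\Sigma$. If $c$ is small, these balls lie in $B(p,3r)\cap\{|P|>t/2\}$. So the set has $\sigma$-measure at most $C\mu(B(p,3r)\cap\{|P|>t/2\})$. Integrating in $t$ and using \eqref{c1a}, we get
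\[
\beta(p,r)^2\lesssim A(p,Cr)^2+r^{-q-2}\int_{B(p,r)}d(x,\Sigma)^2\ud\sigma(x).
\]
A point $x$ contributes to the last term only if $r>d(x,\Sigma)$. Claim 4 and Fubini's theorem therefore give
\begin{equation}\label{beta}
\int_{\Sigma_{11}}\mathcal J\ud\mu\lesssim1,\qquad\text{where }\ \mathcal J(p)=\int_{\rho(p)}^1\beta(p,r)^2\frac{\mathrm dr}r.
\end{equation}
If $\mathcal J(p)\lesssim1$ and $d(z,p)\lesssim r'\approx\rho(p)$, then also $\int_{r'}^1\beta(z,r)^2\ud r/r\lesssim1$.

Suppose that \eqref{few} fails. By \eqref{beta}, the steep $j$ for which $B_j$ contains a point with $\mathcal J\le C$ satisfy $\sum\rho_j^q\ge\kappa/2$. Apply Vitali's lemma to the balls $B(p_j,2\rho_j/\eta)$. The $(1+\eta\ep)$-balls belonging to the selected $j$ are as required.

Suppose that \eqref{few} holds. By Claim 6 and \eqref{beta}, the points $p\in\Sigma_{1/4}$ with $\rho(p)\le6\tau$ and $\mathcal J(p)\le C$ have measure $\gtrsim1$. Each of them satisfies $d_E(p)\le2\rho(p)$. Otherwise $y+\ep v_{p,\rho(p)}$ would be positive and harmonic in $B(0,2)$, whereas it is close to $y$ on compact subsets of $\G_+$, contrary to Harnack's inequality. Take a maximal $30\tau$-separated set of these points, and the balls of radius $\tau$ centred at nearest points of $E$. These balls are as required. \qed

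\section{The geometric lemma from Carleson estimates}

Here we assume (b), (c), (d), or solvability of the $L^p$ Dirichlet problem, and prove (a). The first lemma supplies a ball to which Theorem~\ref{key} can be applied.

\begin{lem}\label{first}
There is $C$ such that for each $a\in(0,1)$ there is $c>0$ with the following property. Let $u$ be admissible in $B(x,Cr)$, let $u\ge ar$ in $B(x,ar)$, and let $u$ have a zero in $B(x,r)$. Then $B(x,Cr)$ contains a $c$-ball of radius $cr$.
\end{lem}
\begin{proof}
Let $x=0$ and $r=1$. The zero is reached from $0$ by boundedly many horizontal segments of bounded length~\cite[Lemma 1.40]{fs}. Let the first one end at $\exp(t_0Y)$. Put
\[
\phi_t=t-y-k|w|_{\rm Eucl}^2,\qquad U_t=\{y>0,\ \phi_t>0\},
\]
with $k$ so large that the base of $U_{t_0+1}$ lies in $B(0,a/2)$. Let $t\le t_0+1$ be maximal such that $u>0$ in $U_t$. Since $|\nabla\phi_t|\ge1$, the function $e^{k'\phi_t}-1$ is subharmonic in $U_t$ for large $k'$. The maximum principle gives $u\ge c\phi_t$ in $U_t$.

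If $t<t_0+1$, then $u$ has a zero $z\in\partial U_t$, with $y(z)\ge a/2$ and $\phi_t(z)=0$. Then $u\ge c\phi_t$ in $B(z,a/2)$, and Taylor's formula gives the required ball. If $t=t_0+1$, then $u\ge c$ in $B(\exp(t_0Y),c)$, and we pass to the next segment. The second case cannot occur on the last segment.
\end{proof}

\subsection{Low density cubes}
This subsection follows the idea of~\cite[Section 3]{gmt}. For a cube $R$ choose a corkscrew point $x_R$ near $z_R$ and a nearest point $\xi\in E$, so that $t=d_E(x_R)\approx\ell(R)$ and $E\cap B(\xi,t)\subset R$. Let $p_R$ be the point at distance $a^2t$ from $\xi$ on a geodesic from $x_R$ to $\xi$. By \eqref{hm}, for a small fixed $a$,
\[
\om^{x_R}(B(\xi,at))\le\tfrac14,\qquad\om^{p_R}(B(\xi,at))\ge\tfrac34.
\]
Let $LD(R)$ consist of the maximal $I\subset R$ with $\om^{p_R}(I)\le\sigma(I)/(4\sigma(R))$. Let $F_R$ be $E\cap B(\xi,at)$ with these cubes removed. Then $\om^{p_R}(F_R)\ge\frac12$ and $\om^{x_R}(F_R)\le\frac14$. Let $\mathcal F(R)$ be the smallest family which contains $R$, and contains $LD(I)$ along with each $I$. The sets $F_I$, $I\in\mathcal F(R)$, are disjoint.

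\begin{lem}\label{LD}
$\sum_{I\in\mathcal F(R)}\sigma(I)\lesssim\sigma(R)$.
\end{lem}
\begin{proof}
Suppose that the $L^p$ Dirichlet problem is solvable. The point $p_I$ lies in $\Gamma_\alpha(\xi)$ for a set of $\xi$ of measure $\gtrsim\sigma(I)$. Approximating indicators of compact subsets of $F_I$ from above by continuous functions, we get $\sigma(F_I)\gtrsim\sigma(I)$. The lemma follows by disjointness.

In the other cases it suffices to consider a finite subfamily with $\ell(I)\le c\diam E$. The function $h(x)=\sum_I\pm\om^x(F_I)$ is harmonic, with $|h|\le1$. Whatever the other signs are, one choice of the sign of $I$ gives $|h(p_I)-h(x_I)|\ge\frac14$. So for some choice of signs, the family $\mathcal F'$ of cubes satisfying this inequality carries half of the sum.

Let $P_I$ be the geodesic segment from $x_I$ to $p_I$, and $U'_I$ its $d_E(p_I)/2$-neighbourhood. The sets $U'_I$ have bounded overlap. Let $I\in\mathcal F'$. Interior estimates give $\int_{U'_I}|\nabla h|^2d_E\gtrsim\sigma(I)$, which settles the case (b). If $|\varphi-h|\le\frac1{20}$, then the means of $\varphi$ over balls of radius $c\ell(I)$ about $x_I$ and $p_I$ differ by at least $\frac1{10}$. The Poincar\'e inequality~\cite{je} on a chain of balls gives $\int_{U'_I}|\nabla\varphi|\gtrsim\sigma(I)$, which settles (c). Finally, for a fixed large $\alpha$ and all $\xi\in I$, the path $P_I$ lies in $\Gamma_\alpha(\xi)$ at distance $\approx\ell(I)$ from $\xi$. Hence $\sum_{I\in\mathcal F'}\mathbf 1_I\lesssim\mathcal N_{\alpha,1/5,r}h$ with $r\approx\ell(R)$, which settles (d).
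\end{proof}

\subsection{Proof of Theorem~\ref{main} and Corollary~\ref{cor}}
Fix a large constant $C_1$, and let $\Lambda$ be a large parameter. Let $HD(R)$ consist of the maximal $I\subset R$ with
\begin{equation}\label{HD}
\sigma(R)\,\om^{p_R}\big(B(z_I,C_1\ell(I))\big)\ge\Lambda\sigma(I).
\end{equation}
The weak type inequality gives $\sum_{I\in HD(R)}\sigma(I)\lesssim\sigma(R)/\Lambda$. Fix $\tau>0$. Let $\mathcal G(R)$ consist of the cubes $I\subset R$ with $\ell(I)\ge\tau$ which lie in no cube of $LD(R)\cup HD(R)$. Write $\beta_I=\beta(z_I,\ell(I))$. We claim that, uniformly in $\tau$,
\begin{equation}\label{tree}
\sum_{I\in\mathcal G(R)}\beta_I^2\sigma(I)\le C_\Lambda\sigma(R).
\end{equation}

We verify \eqref{JN} for $a_I=\beta_I^2\mathbf 1_{\mathcal G(R)}(I)$ and $J\subset R$. The function $u=\sigma(R)G(\cdot,p_R)$ is admissible in a ball $B=B(z_J,c\ell(J))$ with $E\cap B\subset J$. Let $J'\ni z_J$ be a cube of size $\ell'=2^{-k_0}\ell(J)$, with $k_0$ large and fixed. If $J'\notin\mathcal G(R)$, then the sum in \eqref{JN} has at most $k_0$ nonzero terms on $J'$, and we are done.

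Otherwise $J'$ has neither low nor high density. Put $B'=B(z_{J'},2\ell')$. Testing $\Delta u=\sigma(R)\om^{p_R}$ with a cutoff gives the first of the following estimates. The second follows from \eqref{green} and Fubini's theorem:
\[
\int_{B'}u\gtrsim(\ell')^{Q+1},\qquad\int_{B'\cap\{d_E<a\ell'\}}u\lesssim a^2\Lambda(\ell')^{Q+1}.
\]
For $a$ small in terms of $\Lambda$ we find $x\in B'$ with $d_E(x)\ge a\ell'$ and $u(x)\gtrsim\ell'$. By Harnack's inequality and Lemma~\ref{first}, $B$ contains an $m_0$-ball of radius $\approx_\Lambda\ell(J)$, where $m_0=m_0(\Lambda)>0$.

Apply Theorem~\ref{key} to this ball, then to each resulting ball of radius greater than $\tau$, and so on, $N$ times. We obtain disjoint balls $B(z_i,r_i)\subset B$ centred on $E$, with
\[
\sum_ir_i^q\gtrsim_{\Lambda,N}\sigma(J),\qquad\int_{r_i}^{\ell(J)}\beta(z_i,t)^2\frac{\mathrm dt}t\lesssim_{\Lambda,N}1.
\]
Each has $r_i\le\tau$ or is an $m$-ball with $m=(1+c)^Nm_0$. An $m$-ball contains a ball of radius $\approx r_i$ on which $u\gtrsim mr_i$. By \eqref{green},
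\[
\sigma(R)\,\om^{p_R}(B(z_i,Cr_i))\gtrsim mr_i^q.
\]
If $N=N(\Lambda)$ is large, every cube $I$ which meets $B(z_i,r_i)$ and has $r_i\le\ell(I)<2r_i$ then satisfies \eqref{HD}. So in both cases, the cubes of $\mathcal G(R)$ meeting $B(z_i,r_i)$ have size at least $r_i$. Thus the sum in \eqref{JN} is at most $C_\Lambda$ on $E\cap\bigcup_iB(z_i,r_i)$. This proves \eqref{tree}.

Now fix a cube $R_0$. Let $\mathcal M<\infty$ be the supremum over $R\subset R_0$ of
\[
\sigma(R)^{-1}\sum_{I\subset R,\ \ell(I)\ge\tau}\beta_I^2\sigma(I).
\]
For $I$ in this sum, let $R'$ be the smallest cube of $\mathcal F(R)$ containing it. Then $I\in\mathcal G(R')$, or $I$ lies in a cube of $HD(R')$. By \eqref{tree} and Lemma~\ref{LD},
\[
\mathcal M\le C(C_\Lambda+\mathcal M/\Lambda),
\]
with $C$ independent of $\Lambda$. Choose $\Lambda\ge2C$ and let $\tau\to0$. This gives (a). Together with Section 4, it proves Theorem~\ref{main} and Corollary~\ref{cor}. \qed

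\appendix
\section{The Neumann problem in a vertical half-space}

Let $v$ be harmonic in $\G_+$ and dominated on bounded sets by a power of $1/y$. For $\Psi\in C_c^\infty(W)$,
\begin{equation}\label{ode}
\frac{\mathrm d^2}{\mathrm dt^2}\langle v(\cdot,t),\Psi\rangle=-\Big\langle v(\cdot,t),\sum_jX_j^2\Psi(\cdot,t)\Big\rangle.
\end{equation}
Integrating twice lowers the power of $1/t$ in the bound for $\langle v(\cdot,t),\Psi\rangle$, at the cost of two derivatives of $\Psi$. By iteration, this pairing and its $t$-derivatives are bounded near $t=0$ by seminorms of $\Psi$. Therefore the harmonic function
\[
v^\Psi(x)=\int_W\Psi(w)v(wx)\ud w
\]
is smooth up to $W$, and $\langle\partial v,\Psi\rangle=Yv^\Psi(0)$ defines a distribution.

\begin{proof}[Proof of Proposition~\ref{liou}]
Interior estimates give $|v|\lesssim y^{-Q}$ on bounded sets. After subtracting a multiple of $y$, we have $\partial v=0$. It suffices to prove that each $v^\Psi$ is affine. So we may assume that $v$ is smooth up to $W$, with $Yv=0$ there.

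Such functions satisfy Caccioppoli's inequality on the half-balls $B_R^+=B(0,R)\cap\G_+$. The $L^1$ Sobolev inequality holds on $\G_+$: apply the one on $\G$ to $g\mathbf 1_{\G_+}$ and use $\int_W|g|\le\int_{\G_+}|Yg|$. So Moser's iteration bounds $\sup_{B_R^+}|v|$ by a constant times the mean of $|v|$ over $B_{2R}^+$. In particular $|v|\lesssim(1+|x|)^{3/2}$.

Let $s\ge2$ and $z\in\exp V_s$. Then $D_zv(x)=v(zx)-v(x)=v(xz)-v(x)$ solves the same Neumann problem. Joining $0$ to $z$ by a horizontal path in $\{y\ge0\}$, we get for large $R$
\[
\|D_zv\|_{L^2(B_R^+)}\lesssim_z\|\nabla v\|_{L^2(B^+_{2R})}\lesssim R^{-1}\|v\|_{L^2(B^+_{3R})}.
\]
Applying this twice gives $\sup_{B_R^+}|D_z^2v|\lesssim_zR^{-1/2}$, so $D_z^2v=0$. Hence $v(z^kx)=v(x)+kD_zv(x)$. The left-hand side is $O(k^{3/(2s)})$, so $D_zv=0$.

Thus $v$ descends to $\G/\exp V_s$, with the same growth. By induction we reach $s=1$, where even reflection and the classical Liouville theorem apply.
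\end{proof}

\begin{proof}[Proof of Proposition~\ref{comp}]
(1) The function $v_k$ is harmonic where $y>\ep_k|x|$. Harnack's inequality for $v_k+CR$ gives the convergence and the pointwise bound. By \eqref{ode} the pairings $\langle v(\cdot,t),\Psi\rangle$ are uniformly bounded. Since $|v|\le v+2|x|$, the integral bound follows.

(2) Let $v_*(x)=\liminf_{k\to\infty,\,x'\to x}v_k(x')$. This function is lower semicontinuous, is at least $-|x|$, equals $v$ in $\G_+$, and equals $+\infty$ where $y<0$.

\emph{Test functions.} Let $\phi$ be smooth near a point $z\in\overline{\G_+}$, with $\Delta\phi(z)>0$, and with $Y\phi(z)>0$ if $z\in W$. Then $v_*-\phi$ has no finite local minimum at $z$. This is clear if $z\in\G_+$. If $z\in W$, we may assume that the minimum is strict. Along a subsequence, $v_k-\phi$ attains its minimum over a fixed ball around $z$ at points $z_k\to z$. Since $\Delta\phi>0$, the function $u_k=y+\ep_kv_k$ vanishes at $z_k$. So in that ball
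\[
u_k\ge(y+\ep_k\phi)-(y+\ep_k\phi)(z_k),\qquad|\nabla(y+\ep_k\phi)(z_k)|\ge1+\ep_kY\phi(z_k).
\]
By Taylor's formula, $B(z_k,\eta_k)$ is a $(1+\eta_k\ep_k)$-ball for large $k$, a contradiction.

\emph{Comparison.} Put $\Phi=(C+\|w\|^{2s!})(2-y^2)$. For large $C$ we have $\Delta\Phi<0$ and $\Phi\ge|x|$ on $\{0\le y\le1\}$. Also $Y\Phi=0$ on $W$, and $\Phi$ grows superlinearly. Let $0<t\le1$ and $\theta>0$. Let $\phi$ be smooth and bounded on $\{0\le y\le t\}$, with $\Delta\phi\ge0$ there and $Y\phi\ge0$ on $W$. Then
\begin{equation}\label{cp}
\phi\le v+\theta\Phi\ \text{ on }\{y=t\}\quad\Longrightarrow\quad\phi\le v_*+\theta\Phi\ \text{ on }\{0\le y\le t\}.
\end{equation}
Indeed, for $\theta'>0$ the function $v_*+\theta\Phi-\phi-\theta'y$ attains its minimum on the slab. By the previous paragraph it does so on $\{y=t\}$. Let $\theta'\to0$. The same argument applies with $0$ in place of $v$ and $v_*$, which is the maximum principle for bounded classical subsolutions. If $v$ is constant, \eqref{cp} with $\phi=v$ and $\theta\to0$ gives $v_*\ge v$. This is the last assertion of (2).

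\emph{The sign of $\partial v$.} For $F\in C_c^\infty(W)$ let $P_tF$ be the variational solution of
\[
\Delta\phi=0\ \text{ in }\{0<y<t\},\qquad Y\phi=0\ \text{ on }W,\qquad\phi(\cdot,t)=F.
\]
The operator $P_t$ commutes with left translations by $W$. So all right-invariant $W$-derivatives of $\phi$ and $Y\phi$ lie in $L^2$. By the Sobolev embedding and the equation, $\phi$ is bounded and smooth on the closed slab. By the maximum principle, there is a positive measure $\pi_t$ on $W$ with $P_tF(w,0)=\int F(ww')\ud\pi_t(w')$. Comparison with $F+C_F(y^2-t^2)$ gives
\[
\int F\ud\pi_t\ge F(0)-C_Ft^2,
\]
where $C_F$ depends only on the support and the $C^2$ norm of $F$.

Since $v+\Phi\ge0$, \eqref{cp} and monotone convergence give
\[
(v_*+\Phi)(w,0)\ge\int(v+\Phi)(ww',t)\ud\pi_t(w').
\]
Let $\Psi\ge0$ and $g=(v+\Phi)^\Psi$. Integrate against $\Psi$ and use Fatou's lemma on the left. On the right, use the previous estimate for a fixed cutoff times $g(\cdot,t)$. We obtain
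\[
g(0,0)\ge\int g(w',t)\ud\pi_t(w')\ge g(0,t)-O(t^2).
\]
Hence $\langle\partial v,\Psi\rangle=Yg(0)\le0$. Integrating \eqref{ode} once and using (1) gives the inequality in (2).
\end{proof}

\begin{thebibliography}{BHHW}
\bibitem[AG]{ag} T. Adamowicz, M. Grysz\'owka, \emph{Carleson measures on domains in Heisenberg groups}, arXiv:2409.01096.
\bibitem[AC]{ac} H. W. Alt, L. Caffarelli, \emph{Existence and regularity for a minimum problem with free boundary}, J. Reine Angew. Math. 325 (1981), 105--144.
\bibitem[BLU]{blu} A. Bonfiglioli, E. Lanconelli, F. Uguzzoni, \emph{Stratified Lie Groups and Potential Theory for their Sub-Laplacians}, Springer, 2007.
\bibitem[BHHW]{bhhw} S. Bortz, P. Hidalgo-Palencia, S. Hofmann, J. Warta, \emph{Parabolic uniform rectifiability is characterized by Carleson measure estimates for bounded caloric functions}, arXiv:2609.15374.
\bibitem[BH]{bh} S. Bortz, S. Hofmann, \emph{Quantitative Fatou theorems and uniform rectifiability}, Potential Anal. 53 (2020), 329--355.
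\bibitem[BHMN]{bhmn} S. Bortz, S. Hofmann, J. M. Martell, K. Nystr\"om, \emph{Solvability of the $L^p$ Dirichlet problem for the heat equation implies parabolic uniform rectifiability}, arXiv:2510.22047.
\bibitem[CG]{cg} L. Capogna, N. Garofalo, \emph{Boundary behavior of nonnegative solutions of subelliptic equations in NTA domains for Carnot--Carath\'eodory metrics}, J. Fourier Anal. Appl. 4 (1998), 403--432.
\bibitem[CGN]{cgn} L. Capogna, N. Garofalo, D.-M. Nhieu, \emph{Properties of harmonic measures in the Dirichlet problem for nilpotent Lie groups of Heisenberg type}, Amer. J. Math. 124 (2002), 273--306.
\bibitem[CLY1]{cly1} V. Chousionis, S. Li, R. Young, \emph{The strong geometric lemma for intrinsic Lipschitz graphs in Heisenberg groups}, arXiv:2004.11447.
\bibitem[CLY2]{cly2} V. Chousionis, S. Li, R. Young, \emph{The Riesz transform on intrinsic Lipschitz graphs in the Heisenberg group}, arXiv:2207.03013.
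\bibitem[Ch]{ch} M. Christ, \emph{A $T(b)$ theorem with remarks on analytic capacity and the Cauchy integral}, Colloq. Math. 60/61 (1990), 601--628.
\bibitem[DS]{ds} G. David, S. Semmes, \emph{Analysis of and on Uniformly Rectifiable Sets}, Amer. Math. Soc., 1993.
\bibitem[De]{de} D. De Silva, \emph{Free boundary regularity for a problem with right hand side}, Interfaces Free Bound. 13 (2011), 223--238.
\bibitem[FS]{fs} G. B. Folland, E. M. Stein, \emph{Hardy Spaces on Homogeneous Groups}, Princeton Univ. Press, 1982.
\bibitem[GMT]{gmt} J. Garnett, M. Mourgoglou, X. Tolsa, \emph{Uniform rectifiability from Carleson measure estimates and $\ep$-approximability of bounded harmonic functions}, Duke Math. J. 167 (2018), 1473--1524.
\bibitem[Gr]{gr} M. Grysz\'owka, \emph{The Quantitative Fatou Property, $\ep$-approximability and Carleson measures}, PhD thesis, IMPAN, Warsaw, 2025.
\bibitem[HLMN]{hlmn} S. Hofmann, P. Le, J. M. Martell, K. Nystr\"om, \emph{The weak-$A_\infty$ property of harmonic and $p$-harmonic measures implies uniform rectifiability}, Anal. PDE 10 (2017), 513--558.
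\bibitem[HMM]{hmm} S. Hofmann, J. M. Martell, S. Mayboroda, \emph{Uniform rectifiability, Carleson measure estimates, and approximation of harmonic functions}, Duke Math. J. 165 (2016), 2331--2389.
\bibitem[Je]{je} D. Jerison, \emph{The Poincar\'e inequality for vector fields satisfying H\"ormander's condition}, Duke Math. J. 53 (1986), 503--523.
\bibitem[KP]{kp} C. Kenig, J. Pipher, \emph{The Dirichlet problem for elliptic equations with drift terms}, Publ. Mat. 45 (2001), 199--217.
\bibitem[MT]{mt} M. Mourgoglou, X. Tolsa, \emph{Harmonic measure and Riesz transform in uniform and general domains}, J. Reine Angew. Math. 758 (2020), 183--221.
\bibitem[NTV]{ntv} F. Nazarov, X. Tolsa, A. Volberg, \emph{On the uniform rectifiability of AD-regular measures with bounded Riesz transform operator: the case of codimension 1}, Acta Math. 213 (2014), 237--321.
\bibitem[OV]{ov} T. Orponen, M. Villa, \emph{Sub-elliptic boundary value problems in flag domains}, arXiv:2006.08293.
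\end{thebibliography}
\end{document}
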